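\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{problem}[subsection]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newcommand\C{{\bf C}}
\newcommand\PP{{\bf P}}
\newcommand\Gr{{\bf G}}
\newcommand\bB{{\bf B}}
\newcommand\bI{{\bf I}}
\newcommand\cO{\mathcal O}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cQ{\mathcal Q}
\newcommand\cS{\mathcal S}
\newcommand\cW{\mathcal W}
\newcommand\cY{\mathcal Y}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\rk{rk}

\begin{document}
\title{$K3$ surfaces of genus 36 and sums of ten squares}
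\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the universal $K3$ surface of genus 36 is rational. In particular the moduli space of primitively polarized complex $K3$ surfaces of degree 70 is unirational. To a general $K3$ surface of this genus we attach a quadric in $\PP^9$. A general point of the surface presents the quadric as the sum of the squares of ten linear forms, the Pl\"ucker vectors of the ten lines on a Bordiga surface in $\PP^4$. Conversely, a general sum of this kind comes from exactly one pointed $K3$ surface.
\end{abstract}
\subjclass{14J28 (Primary), 14J10, 14M20, 14N07 (Secondary)}
\maketitle

\section{Rigid bundles and tensors associated to $K3$ surfaces of genus 36}

\subsection{}\label{1.1}
Let $S$ be a complex $K3$ surface whose Picard group is generated by an ample class $H$ with $H^2=70$. A sheaf with $c_1=dH$ has \emph{degree} $d$. We write its Mukai vector as $(r,d,s)$, where $r$ is the rank and $s=\chi-r$, so that
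$$\chi(A,A')=rs'+r's-70dd'.$$
Stable will mean torsion free and slope stable. A stable sheaf satisfies
\begin{equation}\label{e1}
rs\leq 35d^2+1.
\end{equation}
For coprime $r,d$, stable sheaves exist whenever \eqref{e1} holds. In case of equality there is only one, and it is a rigid vector bundle (cf.\ \cite{Mu1}, \cite[Ch.~10]{Hu}). We use two further facts.

\begin{itemize}
\item[(M)] A simple vector bundle with $r,d$ coprime and $rs\geq 35d^2$ is stable \cite[Prop.~3.14]{Mu1}.
\item[(Y)] Let $A,A'$ be stable, with $A$ locally free and $\rk A\deg A'-\rk A'\deg A=1$. Then a nonsplit extension of $A'$ by $A$ is stable, and so is the universal extension of $A'$ by $A\otimes\Ext^1(A',A)^*$. If $U\subset\Hom(A,A')$ and $\rk(U\otimes A)>\rk A'$, then $U\otimes A\to A'$ is surjective in codimension one and has stable kernel \cite[Lemma~2.1, Cor.~2.2]{Yo}.
\end{itemize}
If the sum of the two Mukai vectors in (Y) violates \eqref{e1}, then $\Ext^1(A',A)=0$. By Serre duality $\RHom(A,A')$ is then a space of dimension $\chi(A,A')$ in degree $0$.

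\subsection{}\label{1.2}
Let $E$ and $F$ be the stable bundles with Mukai vectors $(4,1,9)$ and $(3,1,12)$. The sum $(7,2,21)$ violates \eqref{e1}, so $V=\Hom(E,F)$ has dimension $5$. Every point $x\in S$ therefore defines a $3\times4\times5$ tensor
$$\tau_x:V\to\Hom(E_x,F_x).$$
By (Y) the kernel of $V\otimes F^*\to E^*$ is stable with vector $(11,-4,51+l)$, where $l$ is the length of the cokernel. By \eqref{e1}, $l=0$. Hence there is an exact sequence
$$0\to E\to V^*\otimes F\to F'\to0,$$
where $F'$ is the stable bundle with vector $(11,4,51)$, and $\Hom(F,F')=V^*$.

\subsection{}\label{1.3}
The stable sheaves $Y$ with vector $(5,1,7)$ are locally free, by \eqref{e1} applied to $Y^{**}$. They form a fine moduli space $\hat S$, a $K3$ surface with the same transcendental lattice as $S$. So $\hat S$ also has Picard number one and degree $70$. A universal bundle $\cY$ defines an equivalence $\Psi=\RHom(\cY,-)$ from $D^b(S)$ to $D^b(\hat S)$ (cf.\ \cite{Mu1}, \cite[Ch.~16]{Hu}).

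Let $y=[Y]\in\hat S$. We repeat the argument of \ref{1.2} twice. Since $(9,2,16)$ violates \eqref{e1}, the space $\hat F_y=\Hom(Y,E)$ has dimension $3$. The map $Y\to E\otimes\hat F_y^*$ is injective, and its cokernel is a stable bundle $M$ with vector $(7,2,20)$. Since $(10,3,32)$ violates \eqref{e1}, the space $\hat E_y=\Hom(M,F)$ has dimension $4$. The map $M\to F\otimes\hat E_y^*$ is injective, and its cokernel is a stable bundle $Y'$ with vector $(5,2,28)$. As $y$ varies we get an exact sequence of vector bundles on $S\times\hat S$,
\begin{equation}\label{e2}
0\to\cY\to E\boxtimes\hat F^*\xrightarrow{\ \psi\ }F\boxtimes\hat E^*\to\cY'\to0.
\end{equation}
On $S\times\{y\}$ the map $\psi$ is given by a tensor $\hat\tau_y:V^*\to\Hom(\hat E_y,\hat F_y)$. At the point $(x,y)$ it is the contraction of $\tau_x$ with $\hat\tau_y$, a $12\times12$ matrix of rank $7$.

\begin{lemma}\label{1.4}
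The construction is symmetric in $S$ and $\hat S$. After a twist of $\cY$ by a line bundle, $\hat E$ and $\hat F$ are the stable bundles on $\hat S$ with vectors $(4,1,9)$ and $(3,1,12)$, and $\Hom(\hat E,\hat F)=V^*$. The family $\cY'^*$ identifies $S$ with the moduli space of stable bundles on $\hat S$ with vector $(5,1,7)$, and the sequence \eqref{e2} of this family is the dual of \eqref{e2}.
\end{lemma}

\begin{proof}
The complex $E'=[V\otimes E\to F]$ in degrees $0,1$ is a shifted spherical twist of $F$, and $\RHom(E',E)=V^*$. We have $\Psi(E)=\hat F$. The exact sequence
$$0\to\Hom(M,F)\to V\otimes\Hom(Y,E)\to\Hom(Y,F)\to0$$
and the vanishing of the higher Ext groups give $\Psi(E')=\hat E$. So $\hat E,\hat F$ are simple rigid bundles with $\RHom(\hat E,\hat F)=V^*$, and they are stable by (M).

For two simple rigid bundles on any $K3$ surface, with ranks $r,r'$ and first Chern classes $c,c'$, one has
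\begin{equation}\label{e3}
\chi=\frac r{r'}+\frac{r'}r+\frac{(rc'-r'c)^2}{2rr'}.
\end{equation}
This and stability give $4\deg\hat F-3\deg\hat E=1$. After a twist both degrees are $1$.

The complex $F_x^*\otimes E'\to E_x^*\otimes E\to\cO_x$ is obtained from $\cO_x$ by the spherical twists in $E$ and then $E'$. Its transform by $\Psi$ is part of the dual of \eqref{e2} on $\{x\}\times\hat S$:
$$0\to\cY'^*_x\to F_x^*\otimes\hat E\to E_x^*\otimes\hat F\to\cY_x^*\to0.$$
So the kernel, image and cokernel of the middle map are images of $\cO_x$ under equivalences. They are simple, with $rs=35d^2$. From $\chi(\hat F,\cY_x^*)=4$ we get $\deg\cY_x^*=2$. Hence $\cY'^*_x$ has vector $(5,1,7)$ and is stable by (M).

The two inclusions in the last sequence are the universal ones, since otherwise $\hat E$ or $\hat F$ would split off a simple bundle. Finally $x\mapsto\cY'^*_x$ is an injective morphism of $K3$ surfaces, hence an isomorphism.
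\end{proof}

In particular the isomorphism class of $\tau_x$, with $V$ fixed, determines $x$.

\subsection{}\label{1.5}
The first order deformations of $\tau_x$, up to change of bases in $E_x$ and $F_x$, form the fiber at $x$ of
$$T=\operatorname{coker}\bigl(\mathcal End\,E\oplus\mathcal End\,F\to V^*\otimes E^*\otimes F\bigr).$$
Moving $x$ gives a map $T_S\to T$, whose cokernel we call $N$. Define $\hat T$ and $\hat N$ on $\hat S$ in the same way.

Let $\cW=\cY^*\otimes\cY'$, with restrictions $\cW_y$ to $S\times\{y\}$ and $\cW_x$ to $\{x\}\times\hat S$. A deformation of $\tau_x$ or of $\hat\tau_y$ deforms the matrix $\psi$, and so induces a map from its kernel to its cokernel. This map is zero exactly when the rank stays $7$ to first order. On $S\times\hat S$ we obtain homomorphisms
$$N\to\cW\leftarrow\hat N.$$

\begin{lemma}\label{1.6}
$T$ is a vector bundle of rank $36$ and $T_S$ is a subbundle. The map $N_x\to H^0(\hat S,\cW_x)$ is injective for every $x$. The same holds with $S$ and $\hat S$ interchanged.
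\end{lemma}

\begin{proof}
By \ref{1.4} it suffices to treat $\hat T$. The two inclusions $Y\to E\otimes\hat F_y^*$ and $M\to F\otimes\hat E_y^*$ are universal. So an endomorphism of $\hat\tau_y$ is determined by its action on $Y$, and is a scalar. Thus $\hat T$ has constant rank $60-24=36$.

Let $\delta\in\hat T_y$ map to zero in $\Hom(Y,Y')$. The deformed map $\psi$ then has flat kernel, image and cokernel. Its kernel gives a class in $\Ext^1(Y,Y)=T_y\hat S$. If $\delta$ comes from a tangent vector, this class is that vector.

If the class is zero, the kernel is the constant family $Y$. By universality we can make the first inclusion constant, and then the second, by changing bases in $\hat F_y$ and $\hat E_y$. So $\delta=0$. Hence $T_y\hat S$ maps isomorphically onto the kernel of $\hat T_y\to\Hom(Y,Y')$.
\end{proof}

\begin{lemma}\label{1.7}
The bundles $\cW_y$ and $\cW_x$ are stable of rank $25$ and degree $5$.
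\end{lemma}

\begin{proof}
By \ref{1.4} we need only consider $\cW_y=Y^*\otimes Y'$. We use holonomy (cf.\ \cite{BK}). By \cite{Do} the bundles $Y$ and $Y'$ have irreducible Hermite--Einstein connections, and $\cW_y$ is stable if the induced connection is irreducible. Let $G\subset GL_5\times GL_5$ be the Zariski closure of the holonomy group of $Y\oplus Y'$. It is reductive, and it is connected because $S$ is simply connected.

A proper irreducible connected semisimple subgroup of $SL_5$ is $SO_5$ or $PSL_2$, and it fixes a unique smooth quadric. Such a quadric would make $Y$ or $Y'$ selfdual up to a twist. Twice its degree would then be divisible by $5$, but the degrees are $1$ and $2$. So the derived group of $G$ maps onto both factors $SL_5$.

If it were not their product, then by Goursat's lemma $Y'$ would be a twist of $Y$ or of $Y^*$. This is impossible since $2\not\equiv\pm1\pmod 5$. So $G$ acts irreducibly on the fiber of $\cW_y$.
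\end{proof}

\begin{corollary}\label{1.8}
Let $\cG\subset N$ be a nonzero subsheaf of rank $n\leq16$ and degree $k$. Then $\cG\to\cW_y$ is nonzero for general $y$. Moreover $n>5k$ and $k\leq2$. The same holds for $\hat N$.
\end{corollary}

\begin{proof}
The first assertion follows from \ref{1.6}. Apply it to a stable subsheaf of $\cG$ of maximal slope. The image in $\cW_y$ has rank less than $25$, so this slope is less than $1/5$ by \ref{1.7}.

By \ref{1.2}, $T$ is the quotient of $E^*\otimes F'$ by $\mathcal End\,F/\cO_S$. So the kernel of $E^*\otimes F'\to N$ has rank $10$ and degree $0$. The bundle $E^*\otimes F'$ is semistable of slope $5/44$. The preimage of $\cG$ therefore gives $k\leq5(n+10)/44<3$.
\end{proof}

\begin{remark}\label{1.9}
The moduli space $\cF_g$ of primitively polarized $K3$ surfaces of genus $g$ is unirational for $g\leq13$ and $g=16,18,20$, classically for $g\leq5$ and otherwise by Mukai (cf.\ \cite{Mu2}, \cite{Mu3} and their references). Farkas and Verra added $g=14,22$ through the universal surface \cite{FV1}, \cite{FV2}, and Meng added $g=15,21$ \cite{Me1}, \cite{Me2}. For $g>22$ we know only the preprint \cite{Ka}, which asserts unirationality for $g=33$ and sketches an approach to $g=36$. We do not use it. In the other direction, $\cF_g$ has nonnegative Kodaira dimension for $g=41,43,44,47$ and $g\geq49$ \cite{GHS}.

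The description of a $K3$ surface by the tensors attached to a pair of stable bundles is due to Mukai \cite{Mu3}. It was developed, together with a Fourier--Mukai partner, in \cite{Me1}, \cite{Me2}. There the surface is the zero locus of a general section of a vector bundle. Our model is closer to Mukai's description of the general $K3$ surface of genus $20$ by the presentations of a plane sextic as a sum of ten sixth powers \cite{Mu2}.
\end{remark}

Our theorem is \ref{3.5}, and its consequence for $\cF_{36}$ is \ref{3.10}. The proof compares the lower bounds on ranks in \ref{1.8} with upper bounds that come from the projective geometry of a single tensor. The latter are the subject of the second section.

\subsection{Notation}\label{1.10}
$\PP(U)$ is the space of lines in a vector space $U$, and $\Gr(k,U)$ is the Grassmannian of $k$-dimensional subspaces. The annihilator of a subspace is denoted by $\perp$. We identify $\wedge^3V$ with $\wedge^2V^*$. When a tensor $\tau$ is fixed we write $\varphi$ for $\tau(\varphi)$. The universal surface over the generic point of $\cF_g$ is birational to the moduli space $\cF_{g,1}$ of triples $(S,H,x)$.

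\section{Geometry of the Bordiga surface and its double ten}

\subsection{}\label{2.1}
Let $F_0$ be a $3$-dimensional vector space. We call a set $\Gamma=\{\alpha_1,\dots,\alpha_{10}\}\subset\PP(F_0^*)$ \emph{admissible} if
\begin{itemize}
\item no three of its points lie on a line, and no six on a conic;
\item it does not lie on a cubic;
\item for each $i$ the cubic $f_i$ through $\Gamma\setminus\alpha_i$ is smooth.
\end{itemize}
Its ideal then has a resolution
$$0\to E_0\otimes\cO(-1)\to V^*\otimes\cO\to\mathcal I_\Gamma(4)\to0,$$
with $\dim E_0=4$ and $\dim V=5$. The first map is a tensor $\tau:V\to\Hom(E_0,F_0)$. Tensors obtained in this way are also called admissible. They form an open set.

At $\alpha_i$ the first map has a one-dimensional kernel. It is spanned by the syzygy $\beta_i\in E_0$ between $f_iu$ and $f_iu'$, where $u,u'$ are linear forms defining $\alpha_i$. Put
$$\ell_i=\{\varphi\in V\mid\alpha_i\circ\varphi=0\},\qquad
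\pi_i=\{\varphi\in V\mid\varphi\beta_i=0\}.$$
Then $\ell_i^\perp$ is the space of quartics in $V^*$ singular at $\alpha_i$, while $\pi_i^\perp=\langle f_iu,f_iu'\rangle$. So $\dim\ell_i=2$, $\dim\pi_i=3$ and $V=\ell_i\oplus\pi_i$.

The last equality says that the five equations $\alpha(\varphi\beta)=0$, $\varphi\in V$, are transversal at $(\alpha_i,\beta_i)$. They therefore cut out these ten reduced points in $\PP(F_0^*)\times\PP(E_0)$.

\begin{lemma}\label{2.2}
Any four of the $\beta_i$ form a basis of $E_0$. Every nonzero $\varphi\in V$ has rank at least $2$. For $i\neq j$ we have $\ell_i\cap\ell_j=0$ and
$$\ell_j\beta_i=\ker\alpha_i\cap\ker\alpha_j.$$
\end{lemma}

\begin{proof}
The resolution gives $H^1(\mathcal I_\Gamma(2))=E_0$ and $H^1(\mathcal I_\Gamma(1))=\ker(E_0\otimes F_0^*\to V^*)$. The class in the second space of a section of $\cO_\Gamma(1)$ supported at $\alpha_i$ is killed by $u$ and $u'$. So it is a multiple of $\beta_i\otimes\alpha_i$, and $\beta_i$ is the class of a section of $\cO_\Gamma(2)$ supported at $\alpha_i$. A relation among four of the $\beta_i$ would thus give a conic through the other six points.

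The map $\tau$ is injective since $\ell_i\cap\pi_i=0$. If $\varphi=u\otimes g$ had rank one, then $\alpha_i(u)g(\beta_i)=0$ for all ten $i$. But the first factor vanishes at most twice and the second at most three times. So $\varphi$ has rank at least $2$, and hence $\ell_i\cap\ell_j=0$.

Finally $\ell_j\beta_i$ lies in the line $\ker\alpha_i\cap\ker\alpha_j$. If it were zero, then $f_iu$ and $f_iu'$ would both be singular at $\alpha_j$, which they are not.
\end{proof}

\subsection{}\label{2.3}
By \ref{2.2} the scheme $B=\{\rk\varphi\leq2\}\subset\PP(V)$ is the blowup of the plane at $\Gamma$, embedded by the quartics through $\Gamma$. This is the Bordiga surface. It is arithmetically Cohen--Macaulay, its ideal is generated by four cubics, and $\tau$ is its Hilbert--Burch matrix.

For fixed $V$ these admissible surfaces form a smooth irreducible open set $\bB$ of dimension $36$ in the Hilbert scheme. Its tangent space is the space of deformations of $\tau$ up to change of bases in $E_0$ and $F_0$ (cf.\ \cite{El}). Since $B$ spans $\PP(V)$ and has no vector fields, $\mathfrak{sl}(V)\to T_B\bB$ is injective.

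Let $h$ be the class of a line in the plane, and $\Delta_i=\PP(\ell_i)$ the exceptional lines. The strict transform of $f_i$ is a smooth cubic in the plane $\PP(\pi_i)$. Since $\pi_i^\perp\cap\pi_j^\perp=0$, two of these planes meet in a single point $p_{ij}$. It is the point where the two cubics meet on $B$, and on $f_i$ it has class
\begin{equation}\label{e4}
p_{ij}\sim3h-\sum_{k\neq i,j}\alpha_k.
\end{equation}
So for fixed $i$ the $p_{ij}$ are nine distinct points of a smooth plane cubic. In particular \emph{no four of them are collinear, and the nine do not lie on a conic}.

By \ref{2.2}, $\ell_j$ meets $\pi_i$ exactly when $i\neq j$. This is the classical double ten of lines and planes (cf.\ \cite{Ro}). It follows that suitable Pl\"ucker vectors $l_i$ of the $\ell_i$ and $p_i$ of the $\pi_i$ are dual bases of $\wedge^2V$ and $\wedge^3V$.

We say that $B$ is \emph{polar} to a quadratic form $q\in\Sym^2(\wedge^2V)$ on $\wedge^3V$ if
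$$q=\lambda_1l_1^2+\dots+\lambda_{10}l_{10}^2,\qquad\lambda_i\in\C^*.$$
Equivalently, $q:\wedge^3V\to\wedge^2V$ maps each $p_i$ to a nonzero multiple of $l_i$. The incidence
$$\bI=\{(B,[q])\mid B\in\bB\text{ is polar to }q\}$$
is smooth and irreducible of dimension $45$. Let $\Phi:\bI\to\PP(\Sym^2\wedge^2V)$ be the projection, and let $m(B,q)$ be the dimension of the kernel of $d\Phi$. This kernel is the space of first order deformations of $B$ that stay polar to $q$. We shall bound $m$ at all points of $\bI$.

\begin{lemma}\label{2.4}
A first order deformation of $B$ that fixes $\ell_i$ and $\pi_i$ for four indices $i$ is zero.
\end{lemma}

\begin{proof}
Let the indices be $1,\dots,4$, and let $\delta\tau$ be the deformation. The points $(\alpha_i,\beta_i)$ deform with $\tau$. The four $\beta_i$ form a basis and the four $\alpha_i$ a projective frame, so after a change of bases they are all fixed.

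Now $\varphi\mapsto\tau(\varphi)\beta_i$ is an isomorphism $V/\pi_i\to\ker\alpha_i$ of $2$-dimensional spaces. By \ref{2.2} it takes the images of the three other $\ell_j$ to the three distinct lines $\ker\alpha_i\cap\ker\alpha_j$. Its deformation does the same, so it is a multiple of the original map. Thus $\delta\tau(\cdot)\beta_i=c_i\,\tau(\cdot)\beta_i$ with $c_i\in\C$, and $\delta\tau$ is removed by rescaling the basis $\beta_i$.
\end{proof}

\subsection{}\label{2.5}
Write a deformation of $B$ as $\delta p_i=\sum_jc_{ij}p_j$. Then $\delta l_i=-\sum_jc_{ji}l_j$. The deformation stays polar to $q$ if and only if
\begin{equation}\label{e5}
\lambda_jc_{ij}+\lambda_ic_{ji}=0\qquad(i\neq j).
\end{equation}

Fix $i$, and index the coordinates of $\C^9$ by $j\neq i$. The product $p_i\wedge p_j\in\wedge^4V^*=V$ represents the point $p_{ij}$. Put
$$P_i=\{(u(p_i\wedge p_j))_j\mid u\in V^*\},\qquad
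P_i'=\{(u(l_i\wedge l_j))_j\mid u\in\wedge^4V^*\}.$$
These $3$-dimensional subspaces of $\C^9$ are the conormal spaces of $\Gr(3,V)$ at $p_i$ and of $\Gr(2,V)$ at $l_i$. By \ref{2.3} a nonzero element of $P_i$ has at most three zero coordinates. By \ref{2.2} no coordinate vanishes on $P_i'$.

The row $(c_{ij})_j$ is orthogonal to $P_i$, and the column $(c_{ji})_j$ to $P_i'$. So under \eqref{e5} the row lies in
$$R_i=(P_i+\lambda P_i')^\perp,\qquad\dim R_i=3+e_i,\qquad e_i=\dim(P_i\cap\lambda P_i'),$$
where $\lambda$ acts coordinatewise.

\begin{lemma}\label{2.6}
There is a set $J$ of four indices such that
$$m(B,q)\leq10+\sum_{i\in J}\max(0,e_i-1).$$
If all $e_i$ vanish, then $m(B,q)\leq8$.
\end{lemma}

\begin{proof}
If the $i$-th row vanishes, then by \eqref{e5} so does the $i$-th column. So by \ref{2.4}, $\ker d\Phi$ embeds in $\bigoplus_{i\in J}R_i$ for any set $J$ of four indices. Its image satisfies the six relations \eqref{e5} with $i,j\in J$.

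Enlarge each $R_i$ inside the $6$-dimensional space $P_i^\perp$ to dimension $\max(4,3+e_i)$. Any five coordinates are independent on $P_i^\perp$, since no nonzero element of $P_i$ has four zeros. So a set of coordinates of rank $t\leq2$ on $R_i$ has at most $t+2$ elements. We choose four indices in turn, and rename them $1,2,3,4$.
\begin{itemize}
\item Take any index $1$, and then $2$ with $c_{12}\neq0$ on $R_1$.
\item Take $3$ with $c_{12},c_{13}$ independent on $R_1$ and $c_{23}\neq0$ on $R_2$. This excludes at most $3+2$ of the nine indices different from $1$.
\item Take $4$ with $c_{12},c_{13},c_{14}$ independent on $R_1$, with $c_{23},c_{24}$ independent on $R_2$, and with $c_{34}\neq0$ on $R_3$. This excludes at most $4+2+2$ of the nine.
\end{itemize}
The six relations are now independent, which gives the first bound.

If all $e_i$ vanish, we do not enlarge the $R_i$. A set of coordinates of rank $t\leq1$ on $R_i$ has at most $t+3$ elements. The choice of $3$ then excludes at most $4+3$ indices, so it is still possible. Choose $4$ with $c_{12},c_{13},c_{14}$ independent on $R_1$. We get four independent relations on a space of dimension $12$.
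\end{proof}

\begin{lemma}\label{2.7}
Fix $B$ and $i$. In the $9$-dimensional torus of coefficients $[\lambda]$, the loci $e_i\geq1$, $e_i\geq2$ and $e_i=3$ have dimension at most $5$, $3$ and $1$ respectively. They are invariant under rescaling of $\lambda_i$.
\end{lemma}

\begin{proof}
The number $e_i$ does not involve $\lambda_i$, so we may count dimensions in the torus $(\C^*)^9$ of the other coefficients. We drop the index $i$.

If $e\geq1$, then $\lambda v'=v$ for some nonzero $v\in P$ and $v'\in P'$. These vectors vanish in the same $z\leq3$ coordinates. For $z=0,1,2,3$ the class $[v]$ depends on at most $2,1,0,0$ parameters and $v'$ on at most $3,2,2,2$. Together they determine all but $z$ of the $\lambda_j$. The total is at most $5$.

If $e\geq2$, then $\lambda\Pi\subset P$ for some pencil $\Pi=\langle v,w\rangle\subset P'$. Suppose also $\nu\Pi\subset P$. Then
$$(\lambda v)(\nu w)-(\lambda w)(\nu v)\in\Sym^2P$$
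is a conic through the nine points $p_{ij}$, so it is zero. By unique factorization $(\nu-c\lambda)\Pi=0$ for some $c\in\C$.

If no coordinate vanishes on $\Pi$, then $\Pi$ determines $\lambda$ up to a scalar, and we get at most $2+1$ parameters. Otherwise $\Pi$ is one of at most nine pencils. Only one coordinate vanishes on it, because the $p_{ij}$ are distinct, and we get at most $2$ parameters.

If $e=3$, the same argument applies to a general pencil in $P'$, so $\lambda$ is unique up to a scalar.
\end{proof}

\begin{proposition}\label{2.8}
Let $m$ be the value of $m(B,q)$ at the general point of an irreducible subvariety of codimension $\kappa$ in $\bI$. Then $m\leq18$. If $\kappa\leq7$, then $m\leq7+\max(\kappa,1)$.
\end{proposition}

\begin{proof}
The first bound is \ref{2.6} with $e_i\leq3$. Let $\Lambda$ be a component of a general fiber of the subvariety over its image in $\bB$. Then $\dim\Lambda\geq9-\kappa$, and we apply \ref{2.7} and \ref{2.6} at the general point of $\Lambda$.

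For $\kappa\leq3$ all $e_i$ vanish, and $m\leq8$. For $\kappa\leq5$ all $e_i\leq1$, and $m\leq10$. For $\kappa\leq7$ all $e_i\leq2$, and $m\leq14$.

It remains to exclude $\kappa=6$, $m=14$. In this case $\Lambda$ is a $3$-dimensional component of the locus $e_i\geq2$ for four indices $i$. It is then invariant under a freely acting $4$-dimensional torus, which is absurd.
\end{proof}

For a nondegenerate $q$ consider the intersection of two Grassmannians in $\PP^9$,
$$X_q=\Gr(2,V)\cap q\bigl(\Gr(3,V)\bigr)\subset\PP(\wedge^2V).$$
It contains the ten points $[l_i]$ for every $B$ polar to $q$. Transversal intersections of this kind are the Calabi--Yau threefolds of Gross--Popescu, Kanazawa and Kapustka (cf.\ \cite{BCP}). Our forms $q$ are special, and we need only the following.

\begin{proposition}\label{2.9}
For general $(B,q)\in\bI$ the scheme $X_q$ is an integral threefold. The squares $l^2$ with $[l]\in X_q$ span a space of dimension at least $45$.
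\end{proposition}

\begin{proof}
By \eqref{e4} the points $p_{ij},p_{ij'},p_{ij''}$ are collinear if and only if
$$5h\sim2\sum_{k\neq i}\alpha_k-\alpha_j-\alpha_{j'}-\alpha_{j''}\quad\text{on }f_i.$$
This fails for general $\Gamma$. Use the bases $p_i$ and $l_i$ to place $G=\Gr(3,V)$ and $G'=\Gr(2,V)$ in the same $\PP^9$. Then $X_q=\lambda G\cap G'$ for a general element $\lambda$ of the torus.

The points $p_{12},p_{13},p_{23}$ are independent, since otherwise $p_{23}$ would lie in $\PP(\pi_1\cap\pi_2)=p_{12}$. Hence a coordinate plane meets $G$ only in its vertices.

Let $L$ be a coordinate subspace with $k\geq4$ vertices. At a vertex the tangent space of $G\cap L$ has dimension $k-4$, since no three $p_{ij}$ are collinear. A component of dimension at least $k-3$ would meet a coordinate plane in $L$, and so contain a vertex. Therefore $\dim G\cap L\leq k-4$.

The hyperplane sections of $\Gr(2,5)$ are integral fivefolds that span their hyperplanes, and they are singular at most along a plane. In particular $\dim G'\cap L\leq4$ for $k\leq8$.

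We apply Kleiman's transversality theorem \cite{Kl} in the open torus orbit of each coordinate subspace $L$.
\begin{itemize}
\item For $k\leq8$, $X_q$ meets the orbit in dimension at most $1$. For $k\geq4$ this is the count $(k-4)+4-(k-1)$, and for $k<4$ the set $G\cap L$ is finite.
\item For $k=9$, the two fivefolds meet transversally at smooth points. So $X_q\cap L$ is a smooth surface in the orbit.
\item For $k=10$, $X_q$ is a smooth threefold in the orbit.
\end{itemize}
Thus $X_q$ is a proper intersection, regular in codimension one.

Both Grassmannians are arithmetically Cohen--Macaulay. So the same holds for $X_q$, and its homogeneous ideal is generated by ten quadrics. It is connected and normal, hence integral, and the squares span at least $55-10$ dimensions.
\end{proof}

\section{The variety of sums of squares ${\rm VSP}_{\bB}(q,10)$}

\subsection{}\label{3.1}
For a quadratic form $q$ on $\wedge^3V$ put
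$${\rm VSP}_{\bB}(q,10)=\{B\in\bB\mid B\text{ is polar to }q\}=\Phi^{-1}([q]).$$
We return to the surface $S$ of the first section. When $\tau_x$ is admissible we call $x$ admissible, and we write $B_x\subset\PP(V)$ for its Bordiga surface. Similarly we write $\hat B_y\subset\PP(V^*)$. We first show that admissible points exist, and then that all the $B_x$ are polar to a single quadric.

\begin{lemma}\label{3.2}
If $S$ is very general, then the general points of $S$ and of $\hat S$ are admissible.
\end{lemma}

\begin{proof}
The periods of $S$ and $\hat S$ differ by one of countably many lattice isometries, so $\hat S$ is very general along with $S$. Admissibility is an open condition and $\cF_{36}$ is irreducible. So it suffices to find admissible points on the surfaces of Picard number one in some analytic open subset of $\cF_{36}$. We obtain them by deforming an elliptic surface.

Take six general points $\alpha_5,\dots,\alpha_{10}$, a general quintic $R$ singular at them, and four general points $\alpha_1,\dots,\alpha_4$ on $R$. Since $R$ is an irreducible quintic, the first two conditions of \ref{2.1} hold. Each $f_i$ is a general cubic through five or six of the nodes, so it is smooth. The ten points are therefore admissible.

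On their Bordiga surface $B$, let $R$ also denote the smooth strict transform of the quintic. Let $C\in|3h-\Delta_1-\dots-\Delta_4|$ be general. It is an elliptic curve of degree $8$ that spans $\PP(V)$ and meets $R$ transversally.

Put $A=\cO_C(h)$, so that $H^0(A)=F_0$. The quintics through $\Gamma$ form a space of dimension $11$, and none of them contains $C$, since the six nodes are not on a conic. Hence
\begin{equation}\label{e6}
0\to E_0\to V^*\otimes H^0(A)\to H^0(A(1))\to0
\end{equation}
is exact. Thus $\tau$ is recovered from $C\subset\PP(V)$ and $A$.

Next we put $C$ on a $K3$ surface. The nodal curve $C+R$ has class $8h-2\sum\Delta_i$, so it is cut out on $B$ by a quadric $Q$. The rank of $Q$ is at least $3$, as $C$ spans $\PP(V)$. Let $X_0$ be the intersection of $Q$ with a general cubic containing $B$.
\begin{itemize}
\item Outside $B$ it has at most ordinary double points, by Bertini's theorem.
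\item At the smooth points of $C+R$ it is smooth. Indeed $Q$ is smooth there, and the cubics generate the rank two conormal bundle of the curve in $Q$.
\item At a node of $C+R$ the cubic is smooth, and $B$ cuts on $X_0$ a Cartier divisor with a node. So $X_0$ has at worst a singularity of type $A_n$ there.
\end{itemize}
The minimal resolution of $X_0$ is a $K3$ surface $X$ that contains $C$. It carries a line bundle $L$ with $L\cdot C=8$, with $H^0(L)=V^*$ and with no higher cohomology. Deform $(X,L,C,A)$ slightly, so that the Picard number becomes $2$. The tensor defined by \eqref{e6} stays admissible, and all fibers of the pencil $|C|$ become integral.

Let $S_0$ be the moduli space of torsion free sheaves of rank $1$ and degree $3$ on these fibers. Since $\gcd(3,8)=1$, it is a fine moduli space and a $K3$ surface, and a universal sheaf gives an equivalence $D^b(X)\cong D^b(S_0)$ \cite{Br}. The transforms of $\cO_X$ and $L$ are simple rigid bundles $F$ and $F'$ of ranks $3$ and $11$. Their fibers at $[A]$ are $H^0(A)$ and $H^0(A\otimes L)$, and $\RHom(F,F')=V^*$.

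After a twist by a line bundle we have $c_1(F')=4c_1(F)$. By \eqref{e3} the class $H=c_1(F)$ then has square $70$. The two bundles and their five homomorphisms extend over the local deformation space of $(S_0,H)$. On a nearby surface of Picard number one they are stable by (M), and $H$ is ample because $\Hom(F,F')\neq0$. So they are the bundles of \ref{1.2}, and $E_x=\ker(V^*\otimes F_x\to F'_x)$. For $x$ near $[A]$ this is a small deformation of \eqref{e6}, so $x$ is admissible.
\end{proof}

From now on $S$ is very general.

\begin{proposition}\label{3.3}
There is a quadratic form $q_S\in\Sym^2(\wedge^2V)$, canonical up to a scalar, such that $B_x$ is polar to $q_S$ for every admissible $x$.
\end{proposition}

\begin{proof}
On the sevenfold $\PP(F^*)\times_S\PP(E)$ let $a$ and $b$ be the classes of the duals of the tautological line bundles. Let
$$Z=\{(x,\alpha,\beta)\mid\alpha(\varphi\beta)=0\text{ for all }\varphi\in V\}$$
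be the zero scheme of the natural section of $V^*\otimes\cO(a+b)$. By \ref{2.1} it is \'etale of degree $10$ over the admissible points.

For $z=(x,\alpha,\beta)\in Z$ let $F^z$ be the kernel of $\alpha:F\to\cO_x$. It is stable with vector $(3,1,11)$. The space
$$\ell_z=\Hom(E,F^z)=\ker\bigl(V\to(E_x/\beta)^*\bigr)$$
has dimension at least $2$. By (Y), three independent elements would give a stable kernel with vector $(9,2,16+l)$, $l\geq0$, contradicting \eqref{e1}. So the $\ell_z$ form a subbundle $\ell\subset V\otimes\cO_Z$ of rank $2$, and in ${\rm Pic}\,Z$
$$\eta:=\det\ell^*=3a-b-H.$$

By (Y) and \eqref{e1} again, $\ell_z\otimes E\to F^z$ is surjective, and its kernel $Y_z$ is stable with vector $(5,1,7)$. We get a flat family of exact sequences
\begin{equation}\label{e7}
0\to Y_z\to\ell_z\otimes E\to F\to\cO_x\to0,
\end{equation}
in which the last term is twisted by $\cO_Z(a)$. In particular there is a morphism $Z\to\hat S$.

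Fix $[Y_0]\in\hat S$. The complex $\RHom(Y_0,\cY)$ on $\hat S$ is supported at one point. So it has rank zero and trivial determinant, and the same holds for $\RHom(Y_0,Y_z)$ on $Z$. Apply $\RHom(Y_0,-)$ to \eqref{e7} and take determinants. Since $\dim\Hom(Y_0,E)=3$, we find
$$3\eta=5a-H,\qquad\text{hence}\qquad2\eta=2a+b\quad\text{and}\quad4a-3b=2H.$$

A fiber of $Z\to S$ is a linear section of $\PP^2\times\PP^3$ on which $4a=3b$. It contains no line contracted by the projection to $\PP^2$, so this projection is injective. It cannot be onto, since $\cO_{\PP^2}(4)$ has no cube root. So all fibers have dimension at most one, and $Z$ is a local complete intersection surface. By adjunction $\omega_Z=2a+b$. There is therefore an isomorphism
$$\theta:\cO_Z(2\eta)\to\omega_Z.$$

It is unique up to a scalar. Indeed, the Koszul complex of $Z$ shows that the direct image of $\cO_Z$, modulo $\cO_S$, embeds in $\Sym^2F^*\otimes E$. This bundle is semistable of negative slope, so $H^0(\cO_Z)=\C$.

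Elements $u,u'\in\wedge^2V^*$ give sections of $\cO_Z(\eta)$. Using the trace map of $Z\to S$ we define
$$q_S(u,u')={\rm Tr}\bigl(\theta(uu')\bigr)\in H^0(S,\omega_S)\cong\C.$$
At an admissible point $x$ the trace is the sum over the ten points of the fiber. So $q_S=\sum\lambda_il_i^2$, and no $\lambda_i$ is zero because $\theta$ vanishes nowhere.
\end{proof}

\begin{lemma}\label{3.4}
For general $y\in\hat S$ the surface $\hat B_y$ is polar to $q_S^{-1}$.
\end{lemma}

\begin{proof}
Let $(\hat\alpha,\hat\beta)\in\PP(\hat F_y^*)\times\PP(\hat E_y)$ be one of the ten points of $\hat\tau_y$, with subspaces $\hat\ell,\hat\pi\subset V^*$. Put $\ell=\hat\pi^\perp$ and $\pi=\hat\ell^\perp$, so that $V=\ell\oplus\pi$. We must show that $q_S$ maps $\wedge^3\pi$ to $\wedge^2\ell$. By \ref{3.3} it suffices to see that $(\ell,\pi)$ is one of the ten pairs of an admissible $B_x$.

On $S\times\{y\}$, the map $\psi$ restricts to $E\otimes\hat\alpha\to F\otimes\hat\beta^\perp$, which is the natural map $E\to F\otimes\pi^*$. On the quotients it induces the evaluation $\ell\otimes E\to F$.

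By (Y) the kernel of this evaluation is a stable bundle of rank $5$ and degree $1$. The bundle $Y$ maps to it nontrivially, hence isomorphically. Comparing Mukai vectors, we see that the cokernel is $\cO_x$ for some point $x$. So $\ell$ is annihilated by some $\alpha\in F_x^*$.

By the snake lemma the cokernel of $E\to F\otimes\pi^*$ is the kernel of a surjection $Y'\to\cO_x$. It is not locally free at $x$, so some nonzero $\beta\in E_x$ is killed by $\pi$. As $V=\ell\oplus\pi$, the point $(x,\alpha,\beta)$ lies on $Z$. If $x$ is admissible, then $(\ell,\pi)$ is the pair attached to this point.

The pairs $(y,(\hat\alpha,\hat\beta))$ form a surface \'etale over an open subset of $\hat S$. It remains to show that $x$ is a dominant map on each component. The class of $Y$ in the Grothendieck group of $S$ is $2[E]-[F]+[\cO_x]$. If $x$ were not dominant, $\hat S$ would be covered by curves along which this class is constant. Applying $\Psi$, we see that the points of each curve would be rationally equivalent on $\hat S$. Then $CH_0(\hat S)$ would be supported on an ample curve, contrary to Mumford's theorem \cite{Mum}.
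\end{proof}

\begin{theorem}\label{3.5}
The assignment $(S,H,x)\mapsto(B_x,[q_S])$ is a birational map
$$\cF_{36,1}\dashrightarrow\bI/PGL(V).$$
For general $(B,q)\in\bI$, the component of ${\rm VSP}_{\bB}(q,10)$ through $B$ is birational to a $K3$ surface of genus $36$, and the general $K3$ surface of genus $36$ arises in this way.
\end{theorem}

\begin{proof}
Fix $V$, and consider surfaces $(S,H)$ marked by an isomorphism $\PP(V)\cong\PP(\Hom(E,F))$. Their moduli space has dimension $19+24=43$. All our constructions apply to the geometric generic fiber and spread out. So there is a smooth irreducible variety $\cM$, \'etale over this space, with families $\cS$ and $\hat\cS$ that carry the sequence \eqref{e2}. By \ref{3.2}--\ref{3.4} we have a morphism $[q]:\cM\to\PP(\Sym^2\wedge^2V)$ and rational maps between varieties of dimension $45$,
$$\rho=(B_x,[q]):\cS\dashrightarrow\bI,\qquad
\hat\rho=(\hat B_y,[q^{-1}]):\hat\cS\dashrightarrow\hat\bI,$$
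where $\hat\bI$ is the incidence for $V^*$.

Let $t\in\cM$ be very general, with fibers $S$ and $\hat S$. Differentiating $\tau$ and $\hat\tau$ gives linear maps
$$T_t\cM\to H^0(S,N),\qquad T_t\cM\to H^0(\hat S,\hat N).$$
Since $\psi$ has constant rank in the family, the two sections of $\cW$ defined by a tangent vector add up to zero. By \ref{1.6} the two maps therefore have the same kernel.

This kernel is zero. Indeed, the coboundary $H^0(N)\to H^1(T_S)$ gives the Kodaira--Spencer class, so a vector in the kernel only changes the marking, by some $\xi\in\mathfrak{sl}(V)$. The section of $T$ defined by $\xi$ lies in $T_S$, so it vanishes. Hence $\xi=0$ by \ref{2.3}.

Let $K\subset T_t\cM$ be the kernel of $d[q]$. Let $\cN\subset N$ and $\hat\cN\subset\hat N$ be the subsheaves generated by $K$, of ranks $n$ and $\hat n$. For general $x$ and $y$ put
$$K_x=\ker(K\to N_x),\qquad K_y=\ker(K\to\hat N_y),$$
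of dimensions $\kappa$ and $\hat\kappa$. Thus $n+\kappa=\hat n+\hat\kappa=\dim K$. By \ref{1.6}, $K_y$ is also the kernel of $K\to H^0(S,\cW_y)$.

The kernel of $d\rho$ is isomorphic to $K_x$, so the image of $\rho$ has codimension $\kappa$. The preimage of $\cN_x$ in $T_x$ lies in $\ker d\Phi$, so $n+2\leq m(B_x,q)$. The same holds for $\hat\rho$. From \ref{2.8} we get
\begin{equation}\label{e8}
n\leq16,\qquad\text{and}\qquad n\leq5+\max(\kappa,1)\ \text{ if }\kappa\leq7,
\end{equation}
and the same inequalities for $\hat n$ and $\hat\kappa$.

We now prove $\kappa=0$, and then $K=0$. The first step is the usual Brill--Noether estimate on a $K3$ surface of Picard number one (cf.\ \cite{La}).

\begin{lemma}\label{3.6}
Let $\cQ$ be a globally generated torsion free sheaf on $S$. If $\deg\cQ=0$, then $h^0(\cQ)=\rk\cQ$. If $\deg\cQ=1$, there is a stable subsheaf $\cQ^+$ of degree $1$ such that $\cQ/\cQ^+$ is zero or semistable of degree $0$, and
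$$\rk\cQ^+\cdot\bigl(h^0(\cQ)-\rk\cQ\bigr)\leq36.$$
\end{lemma}

\begin{proof}
In degree $0$, general sections trivialize $\cQ$ in codimension one. This gives the first assertion.

All quotients of $\cQ$ have nonnegative degree. So in degree $1$ the Harder--Narasimhan filtration has the stated form. Let $A=(\cQ^+)^{**}$, of rank $w$. By the first assertion $h^0(A)-w\geq h^0(\cQ)-\rk\cQ$. The universal extension of $A$ by $\cO_S\otimes H^1(A)$ is stable by (Y). Its vector is $(w+h^1(A),1,h^0(A)-w)$, and \eqref{e1} gives the inequality.
\end{proof}

\begin{lemma}\label{3.7}
Assume $n\leq\hat n$ and $\kappa\geq1$. Then $k=\deg\cN$ is $1$ or $2$, and
$$n\geq\hat\kappa+5k+1.$$
\end{lemma}

\begin{proof}
The first assertion follows from \ref{3.6} and \ref{1.8}. For general $y$, let $\cG_y'$ be the saturation in $\cN$ of the subsheaf generated by $K_y$. Let $\cG_y''\supset\cG_y'$ be the kernel of $\cN\to\cW_y$. We claim that neither has positive degree.

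The claim implies the lemma. Indeed, the sheaf generated by $K_y$ then has degree $0$, so it has rank $\hat\kappa$ by \ref{3.6}. The subsheaf $\cN/\cG_y''$ of $\cW_y$ has degree at least $k$ and rank less than $25$, so its rank is at least $5k+1$ by \ref{1.7}.

Let $\cG_y$ be one of the two families, and suppose $\deg\cG_y\geq1$ for general $y$. Put $\cQ=\cN/\cG_y$. By \ref{1.8} the maximal destabilizing subsheaf of $\cN$ maps nontrivially to $\cW_y$, and this map factors through $\cQ$. So the globally generated sheaf $\cQ$ has a subsheaf of positive slope, and $\deg\cQ\geq1$. It follows that $k=2$ and $\deg\cG_y=\deg\cQ=1$.

The same subsheaf maps into $\cQ^+$, so $\cQ^+\to\cW_y$ is nonzero. Hence $\rk\cQ^+\geq6$ by \ref{1.7}. Also $\rk\cG_y\geq6$ by \ref{1.8}. As $K/K_y$ embeds in $H^0(\cQ)$,
$$h^0(\cQ)-\rk\cQ\geq\hat n-\rk\cQ\geq\rk\cG_y.$$
By \ref{3.6} both $\cQ^+$ and $\cG_y$ have rank exactly $6$. By \ref{1.8}, $\cG_y$ is stable.

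For a general pair $(y,y')$ the sheaf $\cG_{y'}$ maps nontrivially to $\cW_y$, hence to $\cQ^+$. Both sheaves are stable of rank $6$ and degree $1$, so the map is an isomorphism in codimension one. Thus the general $\cG_{y'}$ all have the same double dual $A$.

The filtration of $\cN$ with factors $\cG_y$, $\cQ^+$, $\cQ/\cQ^+$ shows that $\dim\Hom(A,\cN^{**})\leq2$. Since $\cG_y\cap\cG_{y'}=0$, equality holds and $A\otimes\C^2$ embeds in $\cN^{**}$. At the generic point of $S$ we therefore have $\cG_y=A\otimes\sigma(y)$, for a nonconstant rational map $\sigma:\hat S\dashrightarrow\PP^1$.

Now fix a general $x$ and let $y$ vary. The spaces $\cN_x/\cG_{y,x}$ are the general fibers of a torsion free quotient of $\cN_x\otimes\cO_{\hat S}$. Its degree is six times the degree of the pencil defining $\sigma$, so it is at least $6$.
\begin{itemize}
\item For the family $\cG''$, this quotient is a subsheaf of $\cW_x$. Its degree is at most $5$ by \ref{1.7}.
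\item For the family $\cG'$, its general fiber is $K/(K_x+K_y)$. It is then the quotient of $\hat\cN$ by the saturation of the subsheaf generated by $K_x$, so its degree is at most $\deg\hat\cN\leq2$.
\end{itemize}
Both cases are impossible, and the claim follows.
\end{proof}

\begin{lemma}\label{3.8}
$\kappa=\hat\kappa=0$. In particular $\rho$ is dominant.
\end{lemma}

\begin{proof}
The situation is symmetric in $S$ and $\hat S$, so we may assume $n\leq\hat n$, that is, $\kappa\geq\hat\kappa$. Suppose $\kappa\geq1$. By \ref{3.7}, $\hat n\geq n\geq\hat\kappa+6$.

If $\hat\kappa=0$, then $\hat n=n+\kappa\geq7$, which contradicts \eqref{e8}. The values $1\leq\hat\kappa\leq7$ also contradict \eqref{e8}. So $\kappa\geq\hat\kappa\geq8$.

If $k=2$, then \ref{3.7} gives $n\geq19$, against \eqref{e8}. If $k=1$, then $\rk\cN^+\geq6$ by \ref{1.8}, and \ref{3.6} gives $6\kappa\leq36$. This is again a contradiction.
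\end{proof}

\begin{lemma}\label{3.9}
$K=0$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset\Sym^2(\wedge^2V)$ be the affine cone over the closure of $\Phi(\bI)$. By \ref{3.8} it is also the cone over the closure of the image of $\cM$, so $\dim\Sigma\leq44$. The form $q=q_S$ is a general point of $\Sigma$. Hence $\Sigma$ is smooth at $q$, and \ref{2.9} applies to $X_q$.

If $B$ is polar to $q$, then $\Sigma$ contains the linear space $\langle l_1^2,\dots,l_{10}^2\rangle$, which passes through $q$. As in Terracini's lemma, all the $l_i^2$ lie in $T_q\Sigma$. By \ref{2.9} the points $[l_i]$, for all $B$ polar to $q$, lie in a proper closed subset of the integral threefold $X_q$.

Suppose $K\neq0$. Then there is a curve in $\cM$ through $t$ along which $[q]$ is constant. For a very general point $t'$ of this curve, let $Z_{t'}\subset X_q$ be the closure of the set of lines $\ell_i$ of the admissible $B_x$, $x\in S_{t'}$. By \eqref{e7} such a line determines $x$. So every component of $Z_{t'}$ is a surface that dominates $S_{t'}$. By the previous paragraph these surfaces cannot move, and $Z_{t'}=Z_0$ is independent of $t'$.

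A fixed surface dominates only countably many $K3$ surfaces. This follows from the Torelli theorem, since their transcendental lattices embed, up to scale, in its cohomology. So only the marking varies along the curve, and the subgroup of $PGL(V)$ that preserves $Z_0$ and $[q]$ is infinite.

The identity component of this group acts trivially on $Z_0$, since no component of $Z_0$ is uniruled. It therefore fixes the lines $\ell_i$ of an admissible $B_x$, and by polarity also the planes $\pi_i$. By \ref{2.4} its Lie algebra maps to zero in $T_{B_x}\bB$. This contradicts \ref{2.3}.
\end{proof}

We can now finish the proof of \ref{3.5}. By \ref{3.8} and \ref{3.9} the image of $\Phi$ has dimension $43$. Its general fiber ${\rm VSP}_{\bB}(q_S,10)$ is therefore a smooth surface. By \ref{1.4} and \ref{1.6} the map $x\mapsto B_x$ is injective and unramified. So it identifies the admissible locus of $S$ with an open subset of this surface. Together with \ref{3.8} this proves the second assertion.

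Suppose that two marked pointed surfaces $(S,x)$ and $(S',x')$ have the same very general image $(B,[q])$. Then $S$ and $S'$ are both birational to the component of ${\rm VSP}_{\bB}(q,10)$ through $B$, with $x$ and $x'$ corresponding to $B$. The resulting birational map $S\dashrightarrow S'$ is an isomorphism. It takes $x$ to $x'$, and it preserves the ample generator. So the map of the theorem is dominant and generically injective.
\end{proof}

\begin{corollary}\label{3.10}
The universal $K3$ surface $\cF_{36,1}$ is rational, and the moduli space $\cF_{36}$ is unirational.
\end{corollary}

\begin{proof}
The quotient $\bB/PGL(V)$ is birational to $\Sym^{10}\PP^2/PGL_3$. Let ${\bf k}$ be its function field. The group $PGL_3$ acts generically freely, so the generic orbit is a $PGL_3$-torsor over ${\bf k}$. The associated Severi--Brauer surface contains the generic set $\Gamma$, whose degree $10$ is prime to $3$. So the torsor is trivial.

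Therefore ${\bf k}(t_1,\dots,t_8)$ is the function field of $\Sym^{10}\PP^2$, which is purely transcendental over $\C$ \cite{Ma}. Moreover $\Gamma\subset\PP^2_{\bf k}$, so $V$ and the span of the ten squares $l_i^2$ are vector spaces over ${\bf k}$. The function field of $\bI/PGL(V)$ is thus ${\bf k}(t_1,\dots,t_9)$. It is purely transcendental over $\C$, and we conclude by \ref{3.5}.
\end{proof}

Tensors of format $3\times4\times5$ also occur with the roles of the three factors permuted. In genus $20$ the rigid bundles have ranks $5$ and $4$, and one finds Mukai's sums of ten sixth powers. In genus $27$ the rigid bundles with Mukai vectors $(3,H,9)$ and $(5,2H,21)$ have $\chi=4$. We have not treated this case.

\begin{problem}
Is $\cF_{27}$ unirational? More precisely, does the general $K3$ surface of genus $27$ parametrize presentations of a quaternary quartic as a sum of ten fourth powers, where the ten points are the degeneracy locus of a $3\times5$ matrix of linear forms?
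\end{problem}

\end{document}
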